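\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\bMob}{\mathbf{Mob}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fv}{\mathfrak{v}}

\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{cor}[te]{Corollary}
\newtheorem{prop}[te]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newtheorem{ex}[te]{Example}

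\title{On finite generation of saturated algebras of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, a subalgebra of a function field which equals its own multiplier module with respect to a pluricanonical form is Noetherian. No grading, boundedness or Fano hypothesis is needed, and among subalgebras of affine domains the condition characterises the finitely generated algebras of klt type. In the log canonical case we identify the obstructions and reduce finite generation to that of log canonical rings. As an application we prove the Calabi--Yau version of Shokurov's finite generation conjecture in every dimension and rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finitely generated field over an algebraically closed field $k$ of characteristic zero. Many rings arise as subalgebras $R\subset K$ with no generators in sight. Canonical rings, Cox rings and their restrictions to subvarieties are of this kind, and so are the rings in Hilbert's fourteenth problem.

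Finite generation is known for adjoint rings \cite{BCHM,CL12}, which consist of \emph{all} sections of given divisors. For more general graded algebras Shokurov introduced the condition of \emph{saturation}. He conjectured that it implies finite generation on weak Fano klt pairs \cite[Conjecture 4.39]{Sho03}. This is the FGA conjecture, and its Calabi--Yau version is known as 0LP, see \cite{Amb04}. Shokurov proved FGA in dimension at most $2$, and Ambro proved the toric case \cite{Amb05}. Lazi\'c \cite{Laz07} asked for general natural conditions which force an algebra of rational functions to be finitely generated. He extended FGA to gradings of higher rank, and proved the extension on affine curves.

The aim of this paper is to give such a condition for arbitrary subalgebras of $K$. Let $\omega\neq0$ be a rational $q$-canonical form of $K$. For a geometric valuation $E$ of $K$ set
$$a(E)=1+\tfrac1q\mult_E\omega .$$
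We say that $E$ is \emph{centred on} a subalgebra $S$ if $\mult_E\geq0$ on $S$.

\begin{de}\label{def}
The \emph{multiplier module} of a finitely generated subalgebra $S\subset K$ is
$$\J(S)=\{f\in K:\mult_Ef+a(E)>0\text{ for all $E$ centred on $S$}\}.$$
For any subalgebra $R\subset K$ let $\J(R)=\bigcup\J(S)$, where $S$ runs over the finitely generated subalgebras of $R$. We say that $R$ is \emph{saturated} if $\J(R)\subset R$. We say that $R$ is \emph{klt} (respectively \emph{log canonical}) if for some such $S$ we have $a(E)>0$ (respectively $a(E)\geq0$) for all $E$ centred on $S$.
\end{de}

Since $\J(R)$ is an $R$-module, $R$ is saturated and klt exactly when $\J(R)=R$. Our main result is that such algebras are Noetherian.

\begin{te}\label{klt}
Let $R\subset K$ be a $k$-subalgebra such that $\J(R)=R$ for some $\omega$. Then there are an affine variety $U$ of klt type and a directed family of affine open subsets $U_\alpha\subset U$ such that $R=\bigcup\OO(U_\alpha)$. In particular $R$ is Noetherian.

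If moreover $R$ is contained in a finitely generated subalgebra of $K$, or is $\N^r$-graded with finitely generated $R_0$, then $R$ is finitely generated and of klt type.

Conversely, the coordinate ring $R$ of every affine variety of klt type satisfies $\J(R)=R$ for some pluricanonical form of $\Frac R$.
\end{te}

A priori $R$ is cut out by infinitely many valuations which lie on no common model. The following theorem, which allows arbitrary singularities, says that only the valuations with $a(E)\leq1$ matter.

\begin{te}\label{member}
Let $R$ be a saturated integrally closed algebra with fraction field $K$, and let $f\in K$. Assume that
\begin{enumerate}
\item $\mult_Ef\geq0$ for every $E$ centred on $R$ with $0<a(E)\leq1$,
\item there is a finitely generated $S\subset R$ such that $\mult_Ef>0$ for every $E$ centred on $S$ with $a(E)\leq0$.
\end{enumerate}
Then $f\in R$.
\end{te}

Theorem \ref{klt} fails for log canonical algebras in two different ways, see Examples \ref{ex1} and \ref{ex2}. Once these are excluded, nothing more general than a log canonical ring can occur.

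\begin{te}\label{lc}
Let $R$ be a saturated log canonical algebra with fraction field $K$, contained in a finitely generated subalgebra of $K$. Assume that
\begin{enumerate}
\item $R$ is completely integrally closed,
\item there is a finitely generated $S\subset R$ such that every $E$ centred on $S$ with $a(E)=0$ is centred on $R$.
\end{enumerate}
Then $R$ is the degree zero part of the localisation, at one homogeneous element, of the log canonical ring of a projective log canonical pair with function field $K$.
\end{te}

Both assumptions are necessary for $R$ to be normal and finitely generated. By the theorem they are sufficient wherever log canonical rings are finitely generated. This holds in dimension at most $4$ by \cite{Fuj10}. In general it follows from the existence of good minimal models, for which see the recent preprint \cite{Liu26}. None of our proofs uses that work.

Finally we return to graded algebras. The terminology is that of \cite{Laz07} and is recalled in Section \ref{graded}.

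\begin{te}\label{0LP}
Let $(X,\Delta)$ be a klt pair projective over an affine variety $Z$. Let $\mS\subset\N^r$ be a finitely generated monoid which spans $\R^r$, and let $\m\colon\mS\to\bMob(X)$ be superadditive, bounded and $\mathbf A(X,\Delta)$-saturated.
\begin{enumerate}
\item If $K_X+\Delta\sim_{\Q,Z}0$, then $R(X,\m(\mathcal C\cap\mS))$ is finitely generated for every rational polyhedral cone $\mathcal C\subset\Int\mS_\R\cup\{0\}$.
\item If $-(K_X+\Delta)$ is nef and big over $Z$, the same holds. Moreover, the whole algebra $R(X,\m(\mS))$ is finitely generated if and only if $\mult_E\m^\sharp$ is continuous on $\mS_\Q$ for every $E$.
\end{enumerate}
\end{te}

For $r=1$ part (1) is the 0LP conjecture. It contains FGA, and in higher rank it contains \cite[Conjecture A]{Laz07}. Part (2) shows that the discontinuity found in \cite[Remark 5.7]{Laz07} is the only obstruction on the boundary of the cone.

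The main new input is the proof of Theorem \ref{member}. We join an ideal which lies in $R\cdot\OO_Y$ to a larger one by a path of multiplier ideals. Saturation carries us across each jump away from a subset of smaller dimension, and we conclude by induction on that dimension. The two ingredients are familiar: uniform global generation in the style of Siu \cite[9.4]{Lazarsfeld}, and the fact that jumps of multiplier ideals are reduced, cf.\ \cite{ELSV}. The reduction to the fraction field follows Ambro's descent of saturation \cite{Amb04}. Once an algebra is known to be divisorial we apply \cite{BCHM}; for related criteria in the divisorial case see \cite{CP16}.

\subsection{Notation and conventions}

A \emph{pair} $(X,B)$ is a normal variety with a $\Q$-divisor $B$, with arbitrary coefficients, such that $K_X+B$ is $\Q$-Cartier. We write $B=B^+-B^-$ with $B^\pm$ effective and without common components. The log discrepancy of $E$ is $a(E)$, and $B_Y$ is the crepant pullback of $B$ to a model $Y$. A pair is \emph{sub-klt} if all $a(E)>0$, and \emph{klt} if also $B\geq0$. A variety is \emph{of klt type} if it underlies a klt pair. A form $\omega$ gives on each model $X$ the pair with $B_X=-\frac1q\ddiv\omega$, so that $K_X+B_X\sim_\Q0$.

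A log smooth pair is \emph{strongly terminal} if it is sub-klt and $\Supp B^+$ is smooth. Every sub-klt pair has a strongly terminal log resolution, see \cite[Proposition 2.36]{KM98}.

A domain $R$ is \emph{completely integrally closed} if it contains every $f\in\Frac R$ for which there is $c\neq0$ with $cf^N\in R$ for all $N$. We set $\mS_\R=\R_+\mS$ and $\mS_\Q=\Q_+\mS$, and $\Int$ is the topological interior. Finite generation of a $\Z^r$-graded domain is unaffected by restricting the degrees to a subgroup of finite index; we call this \emph{truncation}.

\section{Multiplier modules}

Definition \ref{def} makes sense for any pair $(X,B)$ projective over an affine variety $Z$, with $K=k(X)$, if we only consider algebras which contain $\OO(Z)$. We will need this generality.

\begin{lem}\label{localise}
Let $S$ be finitely generated and let $Y$ be a model of $K$ which maps to $X$ and is projective over $\Spec S$, with $(Y,B_Y)$ log smooth. Then $\J(S)=H^0(Y,\lceil-B_Y\rceil)$. Consequently $\J(W^{-1}R)=W^{-1}\J(R)$ for every algebra $R$ and every multiplicative set $W\subset R\setminus\{0\}$.
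\end{lem}
\begin{proof}
A valuation is centred on $S$ if and only if it has a centre on $Y$. Thus the first claim is the independence of multiplier ideals of the log resolution. It gives $\J(S[1/w])=\J(S)[1/w]$ for $0\neq w\in S$, and the second claim follows by taking unions.
\end{proof}

\begin{lem}\label{terminal}
Let $(Y,B)$ be strongly terminal, and let the centre of $E$ be a point $\xi\in Y$ of codimension $c\geq2$. Then $a(E)>\mult_E\fm_\xi\geq1$.
\end{lem}
\begin{proof}
Choose regular parameters $y_1,\dots,y_c$ at $\xi$ with $B=\sum b_i\ddiv y_i$. Since $(Y,\sum\ddiv y_i)$ is log canonical at $\xi$, we have $a(E)\geq\sum(1-b_i)\mult_Ey_i$. All $b_i$ are less than $1$ and at most one is positive, so $\sum(1-b_i)>1$.
\end{proof}

The next lemma is a form of Ambro's canonical bundle formula. Recall that the restriction of a geometric valuation to a subfield is either trivial or a positive multiple of a geometric valuation.

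\begin{lem}\label{descent}
Let $\omega$ be a pluricanonical form of $K$ and let $F\subset K$ be a subfield with $\J(F)=F$. Then there is a projective pair $(T,B_T)$ with $k(T)=F$ and $-(K_T+B_T)$ nef, whose log discrepancies are
\begin{equation}\label{discriminant}
a_T(P)=\min\{a(E)/e:\ \mult_E|_F=e\mult_P,\ e>0\}.
\end{equation}
Every subalgebra of $F$ has the same multiplier module with respect to $\omega$ and to $(T,B_T)$.
\end{lem}
\begin{proof}
Choose a morphism $g\colon X\to T$ of smooth projective models with $(X,B_X)$ log smooth. By Lemma \ref{localise}, $\J(F)$ is the space of sections of $\lceil-B_X\rceil$ on the generic fibre. Hence the generic fibre is sub-klt, $g_*\OO_X(\lceil-B_X\rceil)$ has rank one, and $g$ is a contraction. Also $K_X+B_X\sim_\Q0$. Under these hypotheses \cite[Theorem 0.2]{Amb04} says that on a sufficiently high $T$ the b-divisor $\mathbf K+\mathbf B$, where $\mathbf B$ is the discriminant, descends, and the moduli part $M_T\sim_\Q-(K_T+B_T)$ is nef. Formula \eqref{discriminant} is the definition of the discriminant.

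For $S\subset F$ we have $\J(S)\subset\J(F)=F$, and valuations trivial on $F$ have $a(E)>0$. So the last claim follows from \eqref{discriminant}.
\end{proof}

\begin{lem}\label{bchm}
Let $(Y,B)$ be a log smooth sub-klt pair projective over an affine variety $Z$, with $-(K_Y+B)$ nef over $Z$. Let $D_1,\dots,D_p$ be $\Q$-divisors. Assume that either all $D_i$ are big over $Z$, or $-(K_Y+B)$ is big over $Z$. Set $G_i=B^-+\varepsilon D_i$ for a small rational $\varepsilon>0$. Then:
\begin{enumerate}
\item the ring $\bigoplus_{m\in\N^p}H^0(Y,\sum m_iG_i)$ is finitely generated,
\item the big divisors in the convex hull of the $G_i$ have ample models over $Z$, which are of klt type and finite in number.
\end{enumerate}
\end{lem}
\begin{proof}
By Kodaira's lemma, in both cases $\varepsilon D_i-(K_Y+B)\sim_\Q A_i+\Gamma_i$ with $A_i$ ample, $\Gamma_i\geq0$ and $(Y,B^++\Gamma_i)$ klt. Hence $G_i\sim_\Q K_Y+\Delta_i$, where the pairs $(Y,\Delta_i)$ are klt and all $\Delta_i$ contain one general ample $\Q$-divisor. For such divisors the claims are \cite[Theorem 1.2, Corollaries 1.1.5 and 1.1.9]{BCHM}.
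\end{proof}

\section{Forcing membership}\label{forcing}

In this section we prove Theorem \ref{member} for an arbitrary pair $(X,B)$ projective over an affine variety. Let $n=\dim X$. We may assume that $f$ is not constant and, after enlarging $S$, that $\Frac S=K$.

Choose a smooth model $Y$ which maps to $X$ and is projective and birational over $\Spec S$. We arrange that $f$ is a morphism $Y\to\mathbb P^1$ and that $\Supp B_Y\cup\Supp\ddiv f$ has simple normal crossings. Write $B$ for $B_Y$. By assumption (2), all components of $B$ with coefficient at least $1$ lie in $f^{-1}(0)$. After blowing up further we may therefore assume that $(Y,B)$ is strongly terminal outside $f^{-1}(0)$. In particular it is strongly terminal near
$$\Pi=f^{-1}(\infty).$$
Fix a very ample divisor $L$ on $Y$ such that $L-(K_Y+B)$ is nef over $\Spec S$.

By an \emph{ideal} we mean a nonzero coherent $\OO_Y$-submodule of $K$.

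\begin{de}
An ideal $\fa$ has \emph{margin} $m$ if $\fa\otimes\OO_Y(-mL)$ is globally generated. It is \emph{good} if it is contained in the sheaf of rings $R\cdot\OO_Y$.
\end{de}

An ideal of margin $m$ has every smaller margin. Both properties pass to sums of ideals.

Let $\fa_0\subset\fa_1$ be ideals. Take a log resolution $\pi\colon Y'\to Y$ of $B$, $\fa_0$ and $\fa_1$, and write $\fa_i\OO_{Y'}=\OO_{Y'}(M_i)$. For rational $t\in[0,1]$ set $M_t=(1-t)M_0+tM_1$ and
$$\J_t=\pi_*\OO_{Y'}(\lceil M_t-B_{Y'}\rceil).$$
These ideals increase with $t$, and they all agree where $\fa_0=\fa_1$. The ideal $\J_0$ depends only on $\fa_0$ and we denote it by $\J(\fa_0)$. Its stalk at a point $\xi$ consists of those $h\in K$ for which
\begin{equation}\label{stalk}
\mult_Eh+a(E)>\mult_E\fa_0
\end{equation}
whenever the closure of the centre of $E$ contains $\xi$.

\begin{lem}\label{margin}
If $\fa_0$ and $\fa_1$ have margin $m$, then every $\J_t$ has margin $m-n-1$. If $\fa$ is good and has margin $n+1$, then $\J(\fa)$ is good.
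\end{lem}
\begin{proof}
For $j\leq m-1$ the divisor $M_t-\pi^*(jL+K_Y+B)$ is nef over $\Spec S$. It is big over $\Spec S$ and over $Y$, as both morphisms are birational. Kawamata--Viehweg vanishing over these two bases gives $H^i(Y,\J_t(-jL))=0$ for $i>0$. The first claim follows by Castelnuovo--Mumford regularity.

If $\fa$ is good, then $\fa\subset S'\cdot\OO_Y$ for a finitely generated algebra $S'$ with $S\subset S'\subset R$. Thus $\mult_E\fa\geq0$ for all $E$ centred on $S'$, and \eqref{stalk} gives
$$H^0(Y,\J(\fa))\subset\J(S')\subset R.$$
These sections generate $\J(\fa)$ by the first claim.
\end{proof}

\begin{lem}\label{jumps}
There are rational numbers $0=t_0<\dots<t_l=1$ such that the annihilator of each $\J_{t_{i+1}}/\J_{t_i}$ is a radical ideal.
\end{lem}
\begin{proof}
The coefficients of $M_t-B_{Y'}$ are non-decreasing affine functions of $t$. Include among the $t_i$ all values at which a non-constant coefficient is an integer. Then
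$$\Theta=\lceil M_{t_{i+1}}-B_{Y'}\rceil-\lceil M_{t_i}-B_{Y'}\rceil$$
is a reduced divisor, and $\J_{t_{i+1}}/\J_{t_i}$ embeds in the pushforward of a line bundle on $\Theta$. If a power of a function kills a section of this line bundle, then so does the function.
\end{proof}

The point of the next statement is that the margin required does not depend on the number of jumps.

\begin{prop}\label{key}
For $-1\leq j\leq n-1$ set $m_j=2(n+1)(j+1)$. Let $\fa_0\subset\fa_1$ be ideals of margin $m_j$ such that the support of $\fa_1/\fa_0$ lies in $\Pi$ and has dimension at most $j$. If $\fa_0$ is good, then $\fa_1$ is good.
\end{prop}
\begin{proof}
\noindent\emph{Step 1}: Let $P$ be a component of $\Pi$ with $a(P)\leq1$. Since $a(P)>0$ and $\mult_Pf<0$, assumption (1) of Theorem \ref{member} shows that some $r_P\in R$ has a pole along $P$. Let $\fv$ be the ideal generated by $1$ and these finitely many $r_P$. Multiplication by $\fv$ preserves margins and goodness.

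\medskip\noindent\emph{Step 2}: We argue by induction on $j$. For $j=-1$ the support is empty and there is nothing to prove. Let $j\geq0$. By Lemma \ref{margin} all $\J_t$ have margin $m_j-n-1$, and $\J_0$ is good. Let $\fa=\J_{t_i}$ and $\fa'=\J_{t_{i+1}}$ be as in Lemma \ref{jumps}, and assume that $\fa$ is good. We will show that $\fa'$ is good. Set
$$\fb=\fa\fv+\J(\fa).$$
By Lemma \ref{margin} the ideal $\fb$ is good and has margin $m_{j-1}$. It contains $\fa$.

\medskip\noindent\emph{Step 3}: Let $\xi\in\Pi$ be a generic point of $\Supp(\fa'/\fa)$. We claim that $\fa'_\xi\subset\fb_\xi$. By Lemma \ref{jumps} we have $\fm_\xi\fa'_\xi\subset\fa_\xi$.

If $\xi$ is the generic point of a divisor $P$ with $a(P)\leq1$, then $\fa'_\xi\subset r_P\fa_\xi\subset\fb_\xi$.

Otherwise $a(E)>\mult_E\fm_\xi$ for every $E$ with centre $\xi$. This is clear in codimension one and is Lemma \ref{terminal} in higher codimension. For $h\in\fa'_\xi$ and such $E$ we get
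$$\mult_Eh+a(E)>\mult_Eh+\mult_E\fm_\xi\geq\mult_E\fa .$$
If the centre of $E$ is a proper generisation of $\xi$, then $\fa'=\fa$ there and $a(E)>0$, so again $\mult_Eh+a(E)>\mult_E\fa$. Thus $h\in\J(\fa)_\xi$ by \eqref{stalk}, which proves the claim.

\medskip\noindent\emph{Step 4}: By Step 3 the support of $(\fb+\fa')/\fb$ lies in $\Pi$ and has dimension at most $j-1$. Both $\fb$ and $\fb+\fa'$ have margin $m_{j-1}$, so $\fa'$ is good by induction. After $l$ such steps we find that $\J_1=\J(\fa_1)$ is good. Finally $\fa_1\subset\J_1$ near $\Pi$, where the pair is sub-klt, and $\fa_1=\fa_0$ outside $\Pi$. Hence $\fa_1$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{member}]
Let $m=m_{n-1}$. The $S$-module $H^0(Y,mL)\subset K$ is finite, so $cH^0(Y,mL)\subset S$ for some $c\neq0$. Then $\fa_0=c\,\OO_Y(mL)$ has margin $m$ and equals $\OO_Y(-G)$ for an effective divisor $G$. In particular it is good. By Proposition \ref{key} the ideal $\fa_0+f^l\fa_0$ is good for every $l\geq1$.

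Choose $N\geq1$ such that $(Y,B-Nf^*(0))$ is sub-klt, and then $l$ such that $(Y,B+\frac NlG)$ is sub-klt near $\Pi$. There is a finitely generated $S'$ with $S\subset S'\subset R$ and $f^l\fa_0\subset S'\cdot\OO_Y$. Let $E$ be centred on $S'$. If $\mult_Ef\geq0$, then $N\mult_Ef+a(E)>0$ by the choice of $N$. Otherwise the centre of $E$ lies in $\Pi$, and
$$N\mult_Ef\geq-\tfrac Nl\mult_EG>-a(E).$$
Therefore $f^N\in\J(S')\subset R$, and $f\in R$ because $R$ is integrally closed.
\end{proof}

\section{Klt algebras}

\begin{proof}[Proof of Theorem \ref{klt}]
\noindent\emph{Step 1}: Let $F=\Frac R$. By Lemma \ref{localise} we have $\J(F)=F$. By Lemma \ref{descent} we may replace $K$ by $F$, and $\omega$ by a projective pair with nef anti-log canonical divisor.

Fix a finitely generated $S\subset R$ with $\Frac S=F$ and $1\in\J(S)$. If $S'\supset S$ is finitely generated, then its integral closure lies in $\J(S')$. Hence $R$ is integrally closed. Let $(Y,B)$ be a strongly terminal model projective over $Z=\Spec S$. The divisor $-(K_Y+B)$ is nef over $Z$, and every divisor is big over $Z$.

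Let $\mathcal G$ be the set of prime divisors on $Y$ which are not centred on $R$. For a finite subset $\alpha\subset\mathcal G$ let $D_\alpha$ be the sum of its members and set
$$R_\alpha=\OO\big(Y\setminus\Supp(B^-+D_\alpha)\big).$$
Clearly $R\subset\bigcup R_\alpha$. By Lemma \ref{terminal}, every valuation centred on $R$ with $a(E)\leq1$ is a divisor on $Y$ which lies neither in $\mathcal G$ nor in $B^-$. Condition (2) of Theorem \ref{member} is empty, so this theorem gives $R=\bigcup R_\alpha$.

\medskip\noindent\emph{Step 2}: Choose divisors $D_1,\dots,D_p$ whose convex hull in $N^1(Y/Z)_\R$ is a neighbourhood of the origin, and let $G_i$ be as in Lemma \ref{bchm}. For each $\alpha$ take a small rational $\delta>0$ and set $G_\alpha=B^-+\delta D_\alpha$. By Lemma \ref{bchm} the divisor $G_\alpha$ has an ample model $Y_\alpha$, which is of klt type. The complement $U_\alpha\subset Y_\alpha$ of the pushforward of $G_\alpha$ is affine, and
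$$\OO(U_\alpha)=\bigcup\nolimits_lH^0(Y,lG_\alpha)=R_\alpha .$$

For small $\delta$ the class of $G_\alpha$ lies in the convex hull of the $G_i$. By the negativity lemma the ample model of a big divisor depends only on its numerical class. Hence there are only finitely many models $Y_\alpha$, and one of them occurs for a cofinal set of $\alpha$. Keep only these $\alpha$, and only those which contain a fixed one, say $\alpha_0$. For $\alpha\subset\beta$ the morphism $U_\beta\to U_\alpha$ is the identity at the generic point of the common model, so it is an inclusion of open subsets. This proves the first claim with $U=U_{\alpha_0}$.

Every ideal of $\OO(U_\alpha)$ is extended from $\OO(U)$. Hence so is every ideal of $R$, and $R$ is Noetherian.

\medskip\noindent\emph{Step 3}: A Noetherian $\N^r$-graded ring is finitely generated over its degree zero part. Assume instead that $R\subset k[g_1,\dots,g_l]\subset K$. Choose a normal model $\widetilde Y$ of $K$ projective over $Y$. Each $P\in\mathcal G$ is dominated by a prime divisor on $\widetilde Y$, which must be a pole of some $g_i$. Thus $\mathcal G$ is finite. In both cases $R=\OO(U_\alpha)$ for some $\alpha$.

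\medskip\noindent\emph{Step 4}: Conversely, let $(U,\Delta)$ be an affine klt pair. Every line bundle on $U$ is free, so there is a klt pair $(U,B)$ with $B\geq\Delta$ and $q(K_U+B)\sim0$. Choose $\omega$ with $\ddiv\omega=-qB$. Then $\OO(U)\subset\J(\OO(U))$ since the pair is klt, and the opposite inclusion holds since $a(P)\leq1$ for all prime divisors $P$ on $U$.
\end{proof}

It follows that a saturated algebra can fail to be locally of finite type only along its non-klt locus. In the language of \cite{DK08}, its finite generation ideal contains $\J(R)$.

\begin{cor}
Let $R$ be saturated with respect to a form $\omega$ and contained in a finitely generated subalgebra of $K$. Then $R[1/f]$ is finitely generated for every nonzero $f\in\J(R)$.
\end{cor}
\begin{proof}
By Lemma \ref{localise} we have $\J(R[1/f])=R[1/f]$.
\end{proof}

\section{Log canonical algebras}

\begin{proof}[Proof of Theorem \ref{lc}]
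\noindent\emph{Step 1}: Enlarge $S$ so that $\Frac S=K$ and $a(E)\geq0$ for all $E$ centred on $S$. Let $\Sigma$ be the set of valuations centred on $R$ with $a(E)\leq1$. We claim that
\begin{equation}\label{sigma}
R=\{h\in K:\mult_Eh\geq0\text{ for all }E\in\Sigma\}.
\end{equation}
Choose a nonzero $c\in S$ which vanishes at the centres of all valuations centred on $S$ with $a(E)=0$. By assumption (2) these valuations belong to $\Sigma$. So if $h$ lies in the right hand side, then $ch^N\in R$ for all $N$ by Theorem \ref{member}. Hence $h\in R$ by assumption (1).

\medskip\noindent\emph{Step 2}: The set $\Sigma$ need not lie on one model, but we show that a part of it which does is enough. Let $(Y,B)$ be a log smooth model projective over $Z=\Spec S$. Since $R$ lies in a finitely generated algebra, we may assume that there is a reduced simple normal crossings divisor $\Xi\supset\Supp B$ with $R\subset\OO(Y\setminus\Xi)$. Write $\Xi=D+\sum G_j$, where $D$ is the sum of the components with $a=0$. These are centred on $R$, so $R\subset\OO(Y\setminus\bigcup G_j)$.

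Let $E\in\Sigma$ have its centre in $\bigcup G_j$. We have
$$1\geq a(E)=a(E,Y,\Xi)+\sum a(G_j)\mult_EG_j .$$
The first term is a non-negative integer and the sum is positive. Hence $a(E,Y,\Xi)=0$, so $E$ is a monomial valuation at the generic point of a stratum of $\Xi$. Also its weights along the $G_j$ are bounded.

Fix the stratum and these weights; there are finitely many choices. Increasing the weights along the components of $D$ does not decrease the value of a function whose poles lie in $\bigcup G_j$. By Dickson's lemma the weight vectors along $D$ which occur in $\Sigma$ have finitely many minimal elements. Together with \eqref{sigma} this gives $E_1,\dots,E_p\in\Sigma$ such that
$$R=\big\{h\in\OO\big(Y\setminus\textstyle\bigcup G_j\big):\mult_{E_i}h\geq0\text{ for }i=1,\dots,p\big\}.$$
All prime divisors on $Y\setminus\bigcup G_j$ belong to $\Sigma$. Replace $Y$ by a log resolution of $(Y,\Xi)$ on which all $E_i$ are divisors, and let $G$ be the sum of the finitely many prime divisors on it which are not in $\Sigma$. Then $R=\OO(Y\setminus G)$.

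\medskip\noindent\emph{Step 3}: The divisor $G$ contains $\Supp B^-$ and no component with $a=0$. Let $\overline Z$ be a projective closure of $Z$ with hyperplane section $H$ at infinity. Extend $Y\to Z$ to a morphism $\pi\colon\overline Y\to\overline Z$ from a log smooth compactification. Let $\Theta$ be the closure of $B^++\varepsilon G$ for a small rational $\varepsilon>0$. For $l\gg0$ the divisor
$$Q=\Theta-B_{\overline Y}+l\pi^*H$$
is effective, and its support is the complement of $Y\setminus G$. For a general $H'\in|l\pi^*H|$ the pair $(\overline Y,\Theta+H')$ is log canonical and $K_{\overline Y}+\Theta+H'\sim_\Q Q$. Thus $R=\bigcup_mH^0(\overline Y,mQ)$ is the degree zero part of the localisation of its log canonical ring at a section which cuts out a multiple of $Q$.
\end{proof}

\begin{ex}\label{ex1}
Let $\omega=x^{-1}dx\wedge dy$ and $R=\bigcup_mS_m$, where $S_m=k[y,x/y^m]$. Then $\J(S_m)=(x/y^m)S_m$, so $R$ is saturated and log canonical. The only valuation centred on $S_0$ with $a(E)=0$ is the divisor $(x=0)$, and it is centred on $R$. But $R$ is integrally closed and not completely integrally closed, since $1/y\notin R$. Hence it is not Noetherian.
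\end{ex}

\begin{ex}\label{ex2}
Let $\omega=(xy)^{-1}dx\wedge dy$ and let $R$ be spanned by the monomials $x^iy^j$ with $0\leq j\leq\sqrt2\,i$. The multiplier module of a normal toric algebra is spanned by its interior monomials, so $R$ is saturated and log canonical. It is completely integrally closed, but not Noetherian. Here assumption (2) of Theorem \ref{lc} fails.
\end{ex}

\section{b-Divisorial algebras}\label{graded}

Let $(X,\Delta)$ be a sub-klt pair projective over an affine variety $Z$. Let $\m\colon\mS\to\bMob(X)$ be a superadditive map to the mobile b-divisors, with $\m(0)=0$. The spaces $R_s=H^0(X,\m(s))\subset k(X)$ are finite $\OO(Z)$-modules, and mobility means that
$$\mult_E\m(s)=-\min\{\mult_Ef:f\in R_s\}.$$
The algebra of $\m$ is $R=R(X,\m(\mS))=\bigoplus_{s\in\mS}R_sT^s$.

The map $\m$ is \emph{bounded} if the traces $\m(s)_X$ are supported on a fixed divisor and the limits $\m^\sharp(s)=\lim\m(\kappa s)/\kappa$ exist. Then each $\mult_E\m^\sharp$ is a finite superlinear function on $\mS_\Q$, and so is dominated by a linear function. From $\mathbf A(X,\Delta)$-\emph{saturation} we use only the following property, see \cite[Lemma 4.4]{Laz07}. For $s\in\mS$, $\kappa\geq1$ and $f\in k(X)$,
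\begin{equation}\label{sat}
\mult_Ef+\tfrac1\kappa\mult_E\m(\kappa s)+a(E)>0\ \text{ for all $E$}\quad\Longrightarrow\quad f\in R_s .
\end{equation}

By truncation we assume that $\mS=\mS_\R\cap\Lambda$ for a lattice $\Lambda\subset\Z^r$ of finite index. Let $F\subset k(X)$ be the field generated by the ratios of elements of $R$ of equal degree. There are $s_1\in\mS$ and $0\neq f_1\in R_{s_1}$ such that $F$ is the fraction field of $S_1=R_0[R_{s_1}/f_1]$.

\begin{prop}\label{divisorial}
Let $(Y,B)$ be a strongly terminal pair projective over $Z$, and set $Y^\circ=Y\setminus\Supp B^-$. Let $\m$ be a bounded superadditive map on $Y$ which satisfies \eqref{sat}, and assume $F=k(Y)$. Then there is a superlinear, rationally piecewise linear map $D$ from $\mS_\R$ to a finite dimensional space of divisors on $Y$ such that
$$R_s\subset H^0(Y^\circ,D(s))$$
for all $s\in\mS$, with equality for $s\in\Int\mS_\R$.
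\end{prop}
\begin{proof}
We apply the result of Section \ref{forcing} to $R$ and to the product of $(Y,B)$ with a projective toric variety with its toric boundary. The function field of this pair is $K=\Frac F[\Lambda]=\Frac R$.

\medskip\noindent\emph{Step 1}: The algebra $R$ is integrally closed. Indeed, its integral closure is a graded subring of $F[\mS]$. If $fT^s$ satisfies a homogeneous integral equation of degree $N$, then $\ddiv f+\m(\kappa s)/\kappa\geq0$ for $\kappa=N!$, so $f\in R_s$ by \eqref{sat}.

\medskip\noindent\emph{Step 2}: We show that $R$ is saturated. Let $S$ be generated over $R_0$ by the spaces $R_{e_i}T^{e_i}$, where $e_1,\dots,e_p$ are nonzero and generate $\mS$. Every finitely generated subalgebra of $R$ lies in such an $S$. The module $\J(S)$ lies in $F[\Lambda]$ and is torus invariant, hence graded. Let $0\neq fT^s\in\J(S)$. The toric valuations given by nonzero integral $u$ in the dual cone of $\mS$ are centred on $S$ and have log discrepancy $0$. Thus $s\in\Int\mS_\R$.

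For a valuation $E$ over $Y$ and $u\in\Lambda^*_\Q$ consider
$$v\Big(\sum f_tT^t\Big)=\min_t\big(\mult_Ef_t+\langle u,t\rangle\big).$$
This is a rational multiple of a geometric valuation, with log discrepancy $a(E)$. It is centred on $S$ if $\langle u,e_i\rangle\geq\mult_E\m(e_i)$ for all $i$. By linear programming duality we can choose such a $u$ with
$$\langle u,s\rangle=\sum\xi_i\mult_E\m(e_i)$$
for some vertex $\xi$ of the polytope $\{\xi\in\R_+^p:\sum\xi_ie_i=s\}$. Let $\kappa$ be a common denominator of all its vertices. By superadditivity $\langle u,s\rangle\leq\frac1\kappa\mult_E\m(\kappa s)$. Since $v(fT^s)+a(E)>0$ and $\kappa$ does not depend on $E$, we get $f\in R_s$ from \eqref{sat}.

\medskip\noindent\emph{Step 3}: Let $v$ be any geometric valuation of $K$ centred on $S$. On homogeneous elements it has the form
$$v(fT^s)=l\mult_Ef+\langle u,s\rangle,\qquad l\in\N,\quad u\in\Lambda^*.$$
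If $l=0$, then $u$ lies in the dual cone of $\mS$, and $a(v)\geq1$ when $u=0$. If $l>0$, then $a(v)\geq l\,a(E)>0$, because the product of $E$ with the toric variety, together with the toric boundary, is log canonical over the generic point of $E$.

We draw two conclusions. First, if $a(v)\leq0$, then $v(fT^s)>0$ for all $s\in\Int\mS_\R$. Second, if $a(v)\leq1$ and $l>0$, then by Lemma \ref{terminal} $E$ is a divisor on $Y^\circ$, and $l\leq1/a(E)$. So $l$ divides an integer $\nu$ which depends only on $B$.

\medskip\noindent\emph{Step 4}: For a prime divisor $P$ on $Y^\circ$ set
$$\mathcal U_P=\{u\in\tfrac1\nu\Lambda^*:\langle u,s\rangle\geq\mult_P\m(s)\text{ for all }s\in\mS\}.$$
This set is non-empty by boundedness. The integral vectors $(\nu\langle u,e_i\rangle)_i$ with $u\in\mathcal U_P$ are bounded below, so by Dickson's lemma finitely many of them are minimal. Hence $d_P(s)=\min_{u\in\mathcal U_P}\langle u,s\rangle$ is superlinear and rationally piecewise linear. It vanishes for all but finitely many $P$. Set $D(s)=\sum d_P(s)P$.

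Clearly $R_s\subset H^0(Y^\circ,D(s))$. If $s\in\Int\mS_\R$ and $f\in H^0(Y^\circ,D(s))$, then by Step 3 the element $fT^s$ satisfies both assumptions of Theorem \ref{member}. Therefore $f\in R_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{0LP}]
\noindent\emph{Step 1}: We descend to the field $F$. Let $\mathbf N=\ddiv f_1+\m(s_1)$, and choose an effective Cartier divisor $G$ on $X$ whose pullbacks dominate $\mathbf N$. There is a klt pair $(X,B_X)$ with $K_X+B_X\sim_\Q0$ and $B_X\geq\Delta+\eta G$, where $\eta=0$ in case (1) and $\eta$ is a small positive rational number in case (2). Let $\omega$ be the corresponding form of $k(X)$.

A valuation over $X$ is centred on $S_1$ if and only if $\mathbf N$ vanishes on it. By Lemma \ref{localise} and \eqref{sat},
$$1\in\J(S_1)=\bigcup\nolimits_lH^0\big(X,l\mathbf N+\lceil\mathbf A(X,B_X)\rceil\big)\subset\bigcup\nolimits_lR_{ls_1}/f_1^l\subset F.$$
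Hence $\J(F)=F$. Let $(T,B_T)$ be given by Lemma \ref{descent}.

The classes of the $R_s$ define an additive map $\mS\to k(X)^*/F^*$, which lifts to a homomorphism $\Lambda\to k(X)^*$. Dividing by it we may assume that all $R_s$ lie in $F$. Then $\m(s)$ and $\mathbf N$ are pullbacks of mobile b-divisors of $F$ over $Z$ with the same sections, and we keep the same names for these.

Let $(Y,B)$ be a strongly terminal model of $F$, projective over $Z$, on which $\mathbf N$ descends and whose log discrepancies are $a_T(P)+\eta\mult_P\mathbf N$. These are positive by \eqref{discriminant}. The divisor $-(K_Y+B)$ is nef over $Z$, and in case (2) it is also big. If $\mult_E|_F=e\mult_P$, then \eqref{discriminant} gives
$$a(E,X,\Delta)\geq a(E,X,B_X)+\eta\mult_E\mathbf N\geq e\,a(P,Y,B).$$
Hence \eqref{sat} holds on $(Y,B)$. Boundedness also descends, since every prime divisor on $Y$ is dominated by one on a fixed model of $X$. Let $D$ be given by Proposition \ref{divisorial}.

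\medskip\noindent\emph{Step 2}: We prove finite generation over $\mathcal C$ in both cases. By subdivision and truncation it is enough to treat a monoid $\sum\N e_i$, where the $e_i\in\mS\cap\Int\mS_\R$ are linearly independent and $D$ is linear on their cone. Choose $\lambda$ so large that the divisors $D_i=D(e_i)+\lambda B^-$ satisfy $\m(\sum m_ie_i)_Y\leq\sum m_iD_i$ for all $m_i\in\N$. Each $D_i$ is big over $Z$, because $\kappa e_i-s_1\in\mS$ for large $\kappa$. For $s=\sum m_ie_i\neq0$ and any $\varepsilon>0$ we have
$$R_s\subset H^0\Big(Y,\sum m_i(D_i+\varepsilon^{-1}B^-)\Big)\subset H^0(Y^\circ,D(s))=R_s .$$
Thus the algebra is finitely generated by Lemma \ref{bchm}.

\medskip\noindent\emph{Step 3}: It remains to prove the last claim of (2). We first show that
$$\overline R=\bigoplus\nolimits_{s\in\mS}H^0(Y^\circ,D(s))T^s$$
is finitely generated. Again it is enough to treat a monoid $\sum\N e_i$ as above, where now the $e_i$ may lie on the boundary. As $-(K_Y+B)$ is big, Lemma \ref{bchm} applies to $D_0=0$ and $D_i=D(e_i)$. So the ring with pieces $H^0(Y,\sum_{i\geq0}m_i(D_i+\varepsilon^{-1}B^-))$ is finitely generated. Forgetting $m_0$ maps it onto the required part of $\overline R$.

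Assume that all $\mult_E\m^\sharp$ are continuous. Let $f\in\overline R_s$, and fix $s_0\in\mS\cap\Int\mS_\R$ and $0\neq g\in R_{s_0}$. Then $gf^N\in\overline R_{Ns+s_0}=R_{Ns+s_0}$, so
$$\ddiv f+\tfrac1N\ddiv g+\m^\sharp(s+s_0/N)\geq0 .$$
Letting $N\to\infty$ gives $\ddiv f+\m^\sharp(s)\geq0$. By Step 2 in rank one the algebra of $\m|_{\N s}$ is finitely generated, so $\m^\sharp(s)=\m(\kappa s)/\kappa$ for some $\kappa$. Hence $f\in R_s$ by \eqref{sat}, and $R=\overline R$ is finitely generated.

Conversely, if $R$ is generated over $R_0$ in nonzero degrees $e_1,\dots,e_p$, then
$$\mult_E\m^\sharp(s)=\max\Big\{\sum\xi_i\mult_E\m(e_i):\xi_i\geq0,\ \sum\xi_ie_i=s\Big\},$$
which is a continuous piecewise linear function of $s$.
\end{proof}

\end{document}
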